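\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\conv}{\mathsf{conv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\sxc}{\mathrm{sxc}}
\newcommand{\rk}{\mathrm{rk}_{\mathrm{psd}}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the semidefinite extension complexity of almost all 0/1-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bri\"et, Dadush and Pokutta proved by counting that some 0/1-polytopes in $\R^n$ need semidefinite extensions of size $2^{\frac n4(1-o(1))}$. We prove that
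\begin{enumerate}
\item almost every 0/1-polytope in $\R^n$ has semidefinite extension complexity $2^{\frac n4(1+o(1))}$, so that counting gives the true exponent,
\item the same upper bound holds whenever the vertex set meets all faces of the cube of some dimension $o(n)$.
\end{enumerate}
Along the way, we observe that size $O(2^{n/2})$ suffices for every 0/1-polytope.
\end{abstract}

\section{Introduction}

Take the cone of real positive semidefinite (psd) $k\times k$ matrices, cut it with an affine subspace, and apply an affine map. The least $k$ for which a polytope $P$ arises in this way is its \emph{semidefinite extension complexity}, $\sxc(P)$. With diagonal matrices only, one obtains the linear extension complexity $\xc(P)$ of Yannakakis \cite{Yan}. The theory of the semidefinite version was developed in \cite{FMPTW,GPT}, and superpolynomial lower bounds for explicit polytopes were first proved in \cite{LRS}.

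For a typical 0/1-polytope, the convex hull of a uniformly random subset of $\bits^n$, lower bounds come from counting. Rothvo{\ss} \cite{Rothvoss} obtained $\xc(P)\geq 2^{\frac n2(1-o(1))}$. In 2013, Bri\"et, Dadush and Pokutta \cite{BDP} adapted his argument to get $\sxc(P)\geq 2^{\frac n4(1-o(1))}$. A different proof, with the statement for random polytopes made explicit, is due to Averkov, Kaibel and Weltge \cite{AKW}. Both proofs lose a square root compared with the linear case, which leaves the following question.

\begin{problem}\label{problem}
What is the semidefinite extension complexity of a typical 0/1-polytope in $\R^n$? In particular, is $n/4$ the right exponent?
\end{problem}

To our knowledge, the best upper bound in the literature is the one inherited from linear extensions, $O(2^n/n)$ \cite{HT}. There is also a reason to doubt the lower bound. It allows a program of size $k$ to use about $k^2$ dense equations in $k^2$ variables, and hence $k^4$ coefficients. But such a program cannot keep all these variables non-negative: already a simplex with $k+1$ vertices needs size $k+1$ \cite{GRT}. Nevertheless, we show that $n/4$ is the right exponent. Consequently, $\xc(P)\geq \sxc(P)^{2-o(1)}$ for almost all 0/1-polytopes.

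Our starting point is an idea of Hrube\v{s} and Talebanfard \cite{HT}. They cut a Boolean string in two halves and replace each half by a unit vector of length $2^{n/2}$. A set $A\subseteq\bits^n$ becomes a bipartite graph, whose adjacency matrix fits into the coefficients of $O(2^{n/2})$ linear constraints. The outcome is a polytope with the same Boolean points as $\conv(A)$, though in general larger than $\conv(A)$. We cut the string in four parts, so that each half indexes an \emph{entry of a matrix} of order about $2^{n/4}$. Two further ingredients are needed. First, semidefinite constraints control the entries only on average, and we compensate by storing $A$ in a locally decodable code. Second, we need $\conv(A)$ exactly. We get it by multiplying the relaxation by squares of polynomials of degree $o(n)$.

\section{The main result}

We say that a property holds for \emph{almost every} $A\subseteq \bits^n$ if the fraction of sets having it tends to $1$ as $n\to\infty$. The \emph{notch} of a non-empty $A$ is the least $\nu$ such that $A$ meets every $\nu$-dimensional face of $[0,1]^n$. This parameter comes from Benchetrit et al.\ \cite{BFHW}.

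\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Almost every $A\subseteq\bits^n$ satisfies
\[\Omega(2^{n/4}/n^{1/4})\leq \sxc(\conv(A))\leq 2^{n/4+O(n^{2/3}\log^2 n)}\,.\]
\item If $A\subseteq \bits^n$ has notch $o(n)$, then $\sxc(\conv(A))\leq 2^{n/4+o(n)}$.
\end{enumerate}
\end{theorem}

The upper bounds are the new part, and they are proved in Section~\ref{sec:upper}. The lower bound is essentially that of \cite{BDP}. We include a short proof in Section~\ref{sec:lower}, followed by consequences for sparser random sets and for matroids.

\begin{remark}
We do not determine the maximum of $\sxc$ over \emph{all} 0/1-polytopes. By Theorem~\ref{thm:main} and Proposition~\ref{prop:half} below, it lies between $2^{\frac n4(1-o(1))}$ and $O(2^{n/2})$.
\end{remark}

\section{Sums of squares and a simple bound}

Let $X$ be a finite set, and let $W$ be a linear space of maps from $X$ to some Euclidean space. Denote by $\Sigma(W)$ the convex cone of all finite sums of functions $x\mapsto \|\phi(x)\|^2$ with $\phi\in W$. The \emph{psd rank} $\rk(\mathcal F)$ of a family $\mathcal F$ of non-negative functions on $X$ is the least dimension of a space $W$ with $\mathcal F\subseteq \Sigma(W)$.

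This agrees with the usual notion: $\rk(\mathcal F)\leq k$ iff there are psd $k\times k$ matrices $U_g,V_x$ with $g(x)=\ip{U_g}{V_x}$ for all $g\in\mathcal F$ and $x\in X$. In one direction, let $V_x$ be the Gram matrix of a basis of $W$ evaluated at $x$. In the other, let $W$ consist of the maps $x\mapsto V_x^{1/2}u$, $u\in\R^k$.

Three rules will be used throughout. A single function $g\geq 0$ has psd rank at most one, being the square of $\sqrt g$. Next, $\Sigma(W_1\oplus W_2)$ contains all sums of a member of $\Sigma(W_1)$ and a member of $\Sigma(W_2)$. Finally, $\Sigma(W_1\otimes W_2)$ contains all their products. Once $W$ is fixed, we write
\[g\preceq g'\quad\text{for}\quad g'-g\in\Sigma(W)\,.\]

For $A\subseteq\bits^n$, let $\mathcal L(A)$ be the family of affine functions that are non-negative on $A$, regarded as functions on $A$. If $|A|\geq 2$, Farkas' lemma says that $\mathcal L(A)$ is the cone generated by the slacks of any system of inequalities defining $\conv(A)$ in its affine hull. The semidefinite factorization theorem thus reads as follows.

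\begin{theorem}[Fiorini et al.\ \cite{FMPTW}, Gouveia, Parrilo and Thomas \cite{GPT}]\label{thm:fact}
If $|A|\geq 2$, then $\sxc(\conv(A))=\rk(\mathcal L(A))$.
\end{theorem}

As a warm-up, we note that cutting strings in halves already gives an exact semidefinite description.

\begin{prop}\label{prop:half}
Every 0/1-polytope $P\subseteq\R^n$ has $\sxc(P)\leq 2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}$.
\end{prop}

\begin{proof}
Let $P=\conv(A)$ with $|A|\geq2$, the other cases being trivial. Write $x=(y,z)$, where $y$ has $\lfloor n/2\rfloor$ coordinates, and let $W$ be the space of all real functions $\alpha(y)-\beta(z)$. Every $\ell\in\mathcal L(A)$ has this form, with $\alpha(y)\geq\beta(z)$ on $A$. Hence, on $A$,
\[\ell(y,z)=\int_{\R}\big(\mathbf 1[\alpha(y)>t]-\mathbf 1[\beta(z)>t]\big)^2\,dt\,.\]
Since $\alpha$ and $\beta$ take finitely many values, the integral is a finite non-negative combination of squares of elements of $W$.
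\end{proof}

The proposition can also be assembled from known facts. By \cite{HT}, $P$ is a projection of the edge polytope of a bipartite graph. That polytope has a 0/1 slack matrix, and a $d$-dimensional polytope with such a matrix has $\sxc=d+1$ \cite{GRT}.

\section{The upper bound}\label{sec:upper}

For a Boolean string $\sigma$, let
\[h_\sigma(x):=\sum_{i:\,\sigma_i=0}x_i+\sum_{i:\,\sigma_i=1}(1-x_i)\]
be the affine function measuring Hamming distance from $\sigma$. If $\sigma\notin A$, then $h_\sigma\geq 1$ on $A$. We first certify the much weaker inequalities $h_\sigma\geq 1/C$ for a subexponential $C$. We then derive from them all the inequalities we need. Matrix norms are operator norms, and $\log$ is the binary logarithm.

\subsection{Separating with a margin}

\begin{prop}\label{prop:margin}
There is $C=2^{O(n^{1/3})}$, $C\geq 1$, such that for every $f:\bits^n\to\{\pm1\}$, the functions
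\[x\mapsto f(\sigma)f(x)+Ch_\sigma(x)\,,\qquad \sigma\in\bits^n\,,\]
form a family of psd rank at most $2^{n/4+O(n^{2/3}\log n)}$ on $\bits^n$.
\end{prop}

By adding up to three dummy variables, later set to zero, we can assume that $4$ divides $n$. Put $B:=\bits^{n/4}$ and $N:=|B|$, so that $\bits^n=B^4$.

The proof passes from $x=(a,b,c,d)$ to $\sigma=(a',b',c',d')$ block by block, somewhat as in the cube-based private information retrieval scheme of \cite{CGKS}. The first lemma replaces one block. Its point is that choosing among $N$ vectors of dimension $M$ costs $O(N+M)$ rather than $NM$.

\begin{lemma}\label{lem:one}
Let $Y$ be a finite set and let $w$ map $B\times Y$ to the unit sphere of an $M$-dimensional Euclidean space. Consider the functions
\[(b,y)\mapsto \eps+\eps^{-1}h_{b'}(b)-\ip{u}{w(b',y)-w(b,y)}\,,\]
where $b'\in B$, $\eps>0$, and $u$ is a unit vector. They form a family of psd rank at most $M+2N$.
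\end{lemma}

\begin{proof}
Put $\Delta_{b'}(b,y):=\frac12(w(b',y)-w(b,y))$. The function in question equals
\[\eps^{-1}\|\eps u-\Delta_{b'}\|^2+\eps^{-1}\big(h_{b'}(b)-\|\Delta_{b'}\|^2\big)\,.\]
The map $\eps u-\Delta_{b'}$ lies in the span of the constant maps and the $N$ maps $\Delta_{b'}$, which has dimension at most $M+N$. Each of the $N$ functions $h_{b'}(b)-\|\Delta_{b'}\|^2$ is non-negative: it vanishes if $b=b'$, and otherwise $h_{b'}(b)\geq 1\geq\|\Delta_{b'}\|^2$.
\end{proof}

The second lemma replaces two blocks at once, provided that the relevant table has small norm.

\begin{lemma}\label{lem:two}
Consider the functions on $B\times B$ of the form
\[(c,d)\mapsto \eps+2\kappa^2\eps^{-1}\big(h_{c'}(c)+h_{d'}(d)\big)+Q_{cd}-Q_{c'd'}\,,\]
where $c',d'\in B$, $0<\eps\leq\kappa$, and $Q\in\R^{B\times B}$ satisfies $\|Q\|\leq\kappa$. They form a family of psd rank at most $2N$.
\end{lemma}

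\begin{proof}
Let $W$ be the space of real functions $\alpha(c)+\beta(d)$, and let $e_c$, $c\in B$, be the standard basis of $\R^B$. The quadratic polynomial
\[\eps+\kappa^2\eps^{-1}(\|y\|^2+\|z\|^2)+y^\top Qe_{d'}+e_{c'}^\top Qz+y^\top Qz\]
is non-negative for all $y,z\in\R^B$. Indeed, its last three terms are bounded in absolute value by
\[\frac\eps2+\frac{\kappa^2}{2\eps}\|y\|^2\,,\qquad \frac\eps2+\frac{\kappa^2}{2\eps}\|z\|^2\,,\qquad \frac{\kappa^2}{2\eps}(\|y\|^2+\|z\|^2)\,.\]
It is therefore a sum of squares of affine functions of $(y,z)$. Substitute $y=e_c-e_{c'}$ and $z=e_d-e_{d'}$. The affine functions become elements of $W$, and the last three terms add up to $Q_{cd}-Q_{c'd'}$. It remains to add $\kappa^2\eps^{-1}$ times each of $2h_{c'}(c)-\|e_c-e_{c'}\|^2$ and $2h_{d'}(d)-\|e_d-e_{d'}\|^2$. Each is a non-negative function of a single block, and so it is the square of an element of $W$.
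\end{proof}

An $N\times N$ table of signs has norm at least $\sqrt N$, so Lemma~\ref{lem:two} is of no use for $f$ itself. We apply it instead to correlations between codewords. We use Reed--Muller codes, with the standard decoding along a line (see \cite{BF,Yekhanin}). For a finite field $\F$, real functions on $\F^m$ are given the inner product $\ip{u}{v}:=\E_{\omega\in\F^m}\,u(\omega)v(\omega)$. In particular, $\pm1$-valued functions are unit vectors.

We also need the matrix Bernstein inequality in the following special case.

\begin{theorem}[{Tropp \cite[Theorem 1.6]{Tropp}}]\label{thm:bernstein}
Let $Z_j$ be finitely many independent random real $N\times N$ matrices with $\E Z_j=0$ and $\|Z_j\|\leq 1$. Suppose that $\sum_j\E Z_jZ_j^\top$ and $\sum_j\E Z_j^\top Z_j$ have norm at most $1$. Then, for $t\geq 0$,
\[\Pr\Big[\big\|\textstyle\sum_j Z_j\big\|\geq t\Big]\leq 2N\exp\Big(-\dfrac{t^2/2}{1+t/3}\Big)\,.\]
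\end{theorem}

\begin{lemma}\label{lem:code}
There are a field $\F$ of order $q=2^{O(n^{1/3})}$, an integer $m$ with
\[N\leq M:=q^m\leq N\cdot 2^{O(n^{2/3}\log n)}\,,\]
and an identification of $B$ with a subset of $\F^m$, with the following property. For every $f:B^4\to\{\pm1\}$, there are functions $w^i_{acd}:\F^m\to\{\pm1\}$, where $i\in\{1,2\}$ and $a,c,d\in B$, such that
\begin{enumerate}
\item for all $a,b,c,d\in B$ and $\omega\in\F^m$,
\[f(a,b,c,d)=\prod_{i=1}^2\ \prod_{\lambda\in\F\setminus\{0\}}w^i_{acd}(b+\lambda\omega)\,,\]
\item for all $i$ and $a',c',d'\in B$, the matrix $Q\in\R^{B\times B}$ with $Q_{cd}=\ip{w^i_{a'c'd'}}{w^i_{a'cd}}$ has norm at most $3n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m:=\lceil n^{2/3}\rceil$ and $s:=\lceil N^{1/m}\rceil\geq 2$, and let $q$ be the power of two with $ms<q\leq 2ms$. Then $q\leq 4mN^{1/m}$ and $N\leq q^m\leq (4m)^mN$, as required. Fix $H\subseteq\F$ of size $s$ and identify $B$ with a subset of $H^m$. Let $\chi$ be a non-trivial homomorphism from $(\F,+)$ to $\{\pm1\}$.

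Let $\mathcal R$ be the space of $m$-variate polynomials over $\F$ of degree less than $s$ in each variable. For $g\in\mathcal R$, the polynomial $\lambda\mapsto g(b+\lambda\omega)$ has degree at most $m(s-1)\leq q-2$. We have $\sum_{\lambda\in\F}\lambda^j=0$ for $0\leq j\leq q-2$, and $\F$ has characteristic two. Therefore
\begin{equation}\label{eq:line}
g(b)=\sum_{\lambda\neq0}g(b+\lambda\omega)\qquad\text{for every }\omega\in\F^m\,.
\end{equation}
By interpolation on $H^m$, there are $g_{acd}\in\mathcal R$ with $\chi(g_{acd}(b))=f(a,b,c,d)$ for all $b\in B$. Choose $g^1_{acd}\in\mathcal R$ uniformly and independently, and put
\[g^2_{acd}:=g_{acd}+g^1_{acd}\,,\qquad w^i_{acd}:=\chi\circ g^i_{acd}\,.\]
Since $g^1_{acd}+g^2_{acd}=g_{acd}$, part 1 follows from (\ref{eq:line}).

For part 2, fix $i,a',c',d'$. For this $i$, the polynomials $g^i_{acd}$ are uniform and independent. Condition on $g^i_{a'c'd'}$. Then $Q_{c'd'}=1$, and the other entries of $Q$ are independent and lie in $[-1,1]$. As $\mathcal R$ contains all affine functions, the values of a uniform element of $\mathcal R$ at distinct points are uniform and pairwise independent. Each of the other entries is thus an average of $M$ pairwise independent uniform signs, so it has mean $0$ and variance $1/M\leq 1/N$.

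Apply Theorem~\ref{thm:bernstein} to the matrices $Q_{cd}\,e_ce_d^\top$, $(c,d)\neq(c',d')$, with $t=2n$. We obtain $\|Q\|\leq 2n+1\leq 3n$, except with probability at most $2Ne^{-3n/2}$. There are $2N^3$ choices of $(i,a',c',d')$, and $4N^4e^{-3n/2}=4(2e^{-3/2})^n<1$ for $n\geq4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:margin}]
Take the functions $w^i_{acd}$ from Lemma~\ref{lem:code}. For each of the $K:=2(q-1)$ pairs $(i,\lambda)$ with $\lambda\neq0$, define a map $v$ from $B^4$ to $\{\pm1\}^{\F^m}$ by
\[v(a,b,c,d)_\omega:=w^i_{acd}(b+\lambda\omega)\,.\]
Number these maps $v_1,\dots,v_K$. Then $f(x)=\prod_{j}v_j(x)_\omega$ for every $\omega$.

Choose $W$ so that $\Sigma(W)$ contains the following functions of $x=(a,b,c,d)$:
\begin{enumerate}
\item[(a)] for every $\omega$ and $2\leq j\leq K$, the indicators of the four possible values of the pair $\big(\prod_{l<j}v_l(x)_\omega,\ v_j(x)_\omega\big)$,
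\item[(b)] the functions of Lemma~\ref{lem:one} for each map $v_j$, with $b$ as the distinguished block,
\item[(c)] the functions of Lemma~\ref{lem:one} for the two maps $x\mapsto w^i_{acd}$, with $a$ as the distinguished block,
\item[(d)] the functions of Lemma~\ref{lem:two},
\item[(e)] the functions $x_l$ and $1-x_l$, $1\leq l\leq n$.
\end{enumerate}
This can be done with
\[\dim W\leq 4KM+(K+2)(M+2N)+2N+2n=O(qM)\,,\]
which is within the stated bound. Now fix $\sigma=(a',b',c',d')$.

For any numbers $s_1,\dots,s_K$, telescoping gives
\[\sum_{j=1}^K(1-s_j)-(1-s_1\cdots s_K)=\sum_{j=2}^K(1-s_1\cdots s_{j-1})(1-s_j)\,.\]
(Partial products play the same role in the extension of the parity polytope in \cite{Carr}.) If $s_j=v_j(\sigma)_\omega v_j(x)_\omega$, each term on the right is four times an indicator from (a). Averaging over $\omega$, we get
\begin{equation}\label{eq:parity}
1-f(\sigma)f(x)\preceq\sum_{j=1}^K\big(1-\ip{v_j(\sigma)}{v_j(x)}\big)\,.
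\end{equation}

Consider one map $v=v_j$, given by $(i,\lambda)$. Drop the superscript $i$, and let $Q$ be the matrix from Lemma~\ref{lem:code}. Since $\omega\mapsto b'+\lambda\omega$ is a bijection of $\F^m$,
\[\ip{v(\sigma)}{v(a,b',c,d)}=\ip{w_{a'c'd'}}{w_{acd}}\,.\]
It follows that
\begin{align*}
1-\ip{v(\sigma)}{v(x)}={}&\ip{v(\sigma)}{v(a,b',c,d)-v(a,b,c,d)}\\
&+\ip{w_{a'c'd'}}{w_{a'cd}-w_{acd}}+(Q_{c'd'}-Q_{cd})\,.
\end{align*}
Bound the three terms using (b), (c) and (d), respectively, with $\eps:=1/(3K)$ and $\kappa:=3n$. Together with (e), this yields
\begin{align*}
1-\ip{v(\sigma)}{v(x)}&\preceq 3\eps+\eps^{-1}\big(h_{a'}(a)+h_{b'}(b)\big)+18n^2\eps^{-1}\big(h_{c'}(c)+h_{d'}(d)\big)\\
&\preceq 1/K+54n^2K\,h_\sigma(x)\,.
\end{align*}
Substituting into (\ref{eq:parity}), we obtain $1-f(\sigma)f(x)\preceq 1+Ch_\sigma(x)$ with $C:=54n^2K^2=2^{O(n^{1/3})}$. This is the assertion.
\end{proof}

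\subsection{From a margin to the convex hull}

Let $\mathcal L_\nu(A)$ be the part of $\mathcal L(A)$ given by those affine functions $\ell$ for which $\{x\in\bits^n:\ell(x)\geq0\}$ has notch at most $\nu$. If $A$ has notch at most $\nu$, then $\mathcal L_\nu(A)=\mathcal L(A)$. Fiorini, Huynh and Weltge \cite{FHW} capture inequalities of notch $\nu$ by a linear program, whose size is roughly the $\nu$-th power of the formula size of $A$. We cannot afford a power, and we pay only a factor, which is subexponential for $\nu=o(n)$.

\begin{prop}\label{prop:exact}
Let $A\subseteq\bits^n$ and $C\geq1$, and suppose that the family $\{Ch_\tau-1:\tau\in\bits^n\setminus A\}$ has psd rank at most $k$ on $A$. Let $\nu\geq1$ and $T$ be integers with $2\nu+\log(Cn)\leq T<n$. Then
\[\rk(\mathcal L_\nu(A))\leq (k+1)\cdot 2^{O(\sqrt{Tn}\,\log^2(en/T))}\,.\]
\end{prop}

The closest earlier argument is that of Kurpisz, Potechin and Wirth \cite{KPW}. Using Chebyshev polynomials, they derive $\sum_i x_i\geq1$ from $\sum_i x_i\geq 1/C$ by a sum of squares of low degree; see \cite{KSZ} for other right-hand sides. We use the same tools, but we have to handle arbitrary coefficients and many excluded points at once. The polynomial in the next lemma is of a type familiar from \cite{KLS}.

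\begin{lemma}\label{lem:poly}
For integers $1\leq T\leq n$, there is a real polynomial $F$ of degree $O(\sqrt{Tn}\log(en/T))$ such that $F(0)=1$, $F(1)=\dots=F(T)=0$, and
\[\binom{j+u}{j}F(u)^2\leq 4^{-\min(u,T)}\]
for all integers $0\leq j\leq T$ and all real $u\in[0,n]$.
\end{lemma}

\begin{proof}
Write $\bar u:=\min(u,T)$, $t:=\lfloor\bar u\rfloor$ and $Z(u):=\prod_{i=1}^T(1-u/i)$. Since $\binom{j+u}{j}=\prod_{i=1}^j(1+u/i)\leq\prod_{i=1}^T(1+u/i)^2$, we have
\begin{equation}\label{eq:Z}
\binom{j+u}{j}Z(u)^2\leq\prod_{i=1}^T\Big(1-\frac{u^2}{i^2}\Big)^2\leq\Big(\frac{u^t}{t!}\Big)^4\leq (en/T)^{4\bar u}\,.
\end{equation}
The second inequality holds because $|1-u^2/i^2|$ is at most $u^2/i^2$ for $i\leq u$, and at most $1$ otherwise. The third uses $u^t/t!\leq e^u$ if $u\leq T$, and $T!\geq(T/e)^T$ if $u>T$.

Let $\mathsf T_\mu$ be the Chebyshev polynomial of degree $\mu:=\lceil\sqrt{n/T}\rceil$. It is bounded by $1$ in absolute value on $[-1,1]$. On $[1,\infty)$ it is increasing and convex, with $\mathsf T_\mu(1)=1$ and $\mathsf T_\mu'(1)=\mu^2$. Put
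\[G(u):=\frac{\mathsf T_\mu(1+2(T-u)/n)}{\mathsf T_\mu(1+2T/n)}\,.\]
The denominator is at least $1+2\mu^2T/n\geq 3$, so $|G|\leq1/3$ on $[T,n]$. Also $G(0)=1$, and convexity gives $0\leq G(u)\leq1-2u/(3T)$ on $[0,T]$. Hence $G(u)^2\leq e^{-\bar u/T}$ on $[0,n]$.

Let $F:=Z\cdot G^{\lceil 6T\ln(en/T)\rceil}$. It has the required degree and values. By (\ref{eq:Z}), $\binom{j+u}{j}F(u)^2\leq(en/T)^{-2\bar u}\leq4^{-\bar u}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Let $W_0$ be a space of dimension at most $k$ witnessing the assumption. Take $F$ from Lemma~\ref{lem:poly}, and let $\mathcal P$ be the space of functions on $A$ given by polynomials of degree at most $D:=\deg F+T+3$. Its dimension is at most $(en/D)^D$ if $D\leq n$, and at most $2^n$ otherwise. In both cases, $\dim\mathcal P\leq(en/T)^D$. It therefore suffices to prove $\mathcal L_\nu(A)\subseteq\Sigma(W)$ for
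\[W:=\mathcal P\oplus(\mathcal P\otimes W_0)\,.\]

Let $\ell$ be an affine function as in the definition of $\mathcal L_\nu(A)$. Taking $z_i:=x_i$ or $z_i:=1-x_i$ as appropriate, write $\ell=\gamma_0+\sum_{i=1}^n\gamma_iz_i$ with $\gamma_1,\dots,\gamma_n\geq0$. If $\gamma_0\geq0$, then $\ell\succeq0$ because $z_i=z_i^2$. Otherwise, rescale so that $\gamma_0=-1$. For $S\subseteq\{1,\dots,n\}$, let $\tau_S$ be the Boolean point at which $z$ is the characteristic vector of $S$. Write
\[\ell_S:=\ell(\tau_S)\geq-1\,,\qquad z_S:=\prod_{i\in S}z_i\,,\qquad |z|:=\sum_iz_i\,.\]
On the $|S|$-dimensional face given by $z_i=0$, $i\notin S$, the maximum of $\ell$ is $\ell_S$. By the notch condition, any $\nu$ of $\gamma_1,\dots,\gamma_n$ thus add up to at least $1$. Consequently,
\begin{equation}\label{eq:notch}
\ell_S\geq0\ \text{ if }|S|\geq\nu\,,\qquad \ell_S\geq1\ \text{ if }|S|\geq 2\nu\,.
\end{equation}
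We will use the following identities, valid on the Boolean cube:
\begin{equation}\label{eq:ident}
(\ell-\ell_S)z_S=\sum_{i\notin S}\gamma_i(z_iz_S)^2\,,\qquad
h_{\tau_S}z_S=(|z|-|S|)z_S=\sum_{i\notin S}(z_iz_S)^2\,.
\end{equation}
Define univariate polynomials
\[\Phi(y):=\sum_{j=0}^{T-1}\binom yjF(y-j)^2\,,\qquad
\Theta(y):=C\sum_{j=0}^{\nu-1}(y-j)\binom yjF(y-j)^2\,.\]
We treat the two parts $\ell\cdot\Phi(|z|)$ and $\ell\cdot(1-\Phi(|z|))$ separately.

\medskip\noindent\emph{The first part.}
For $|S|<T$, let $\phi_S:=z_SF(|z|-|S|)\in\mathcal P$. By (\ref{eq:ident}), $\ell\phi_S^2\succeq\ell_S\phi_S^2$ and $(|z|-|S|)\phi_S^2\succeq0$. If $\ell_S\geq0$, this gives $\ell\phi_S^2\succeq0$. If $\ell_S<0$, then $\tau_S\notin A$, and so $(Ch_{\tau_S}-1)\phi_S^2\in\Sigma(\mathcal P\otimes W_0)$. In that case
\[\ell\phi_S^2\succeq-\phi_S^2\succeq-Ch_{\tau_S}\phi_S^2=-C(|z|-|S|)\phi_S^2\,.\]
Thus $\ell\phi_S^2\succeq-C(|z|-|S|)\phi_S^2$ in both cases, and by (\ref{eq:notch}) we have $\ell\phi_S^2\succeq0$ when $|S|\geq\nu$. Sum over all $S$ with $|S|<T$, using $\sum_{|S|=j}z_S=\binom{|z|}{j}$. The result is
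\begin{equation}\label{eq:near}
\ell\cdot\Phi(|z|)\succeq-\Theta(|z|)\,.
\end{equation}

\medskip\noindent\emph{The second part.}
Call a univariate polynomial $R$ \emph{admissible} if it has degree at most $T+2\deg F$, vanishes at $0,1,\dots,T-1$, and is non-negative on the interval $[T,n]$. We claim that every admissible $R$ satisfies
\begin{equation}\label{eq:far}
\ell\cdot R(|z|)\succeq R(|z|)\succeq0\,.
\end{equation}
Indeed, $R(y)=\binom yT\Psi(y)$, where $\Psi$ is a polynomial of degree at most $2\deg F$ that is non-negative on $[T,n]$. By the Markov--Luk\'acs theorem (see \cite[Theorem 3.72]{BPT}), $\Psi$ is a sum of terms
\[(y-T)^{\alpha}(n-y)^{\beta}p(y)^2\,,\qquad \alpha,\beta\in\{0,1\}\,,\quad\deg p\leq\deg F\,.\]
Substitute $y=|z|$ and expand $\binom{|z|}{T}=\sum_{|S|=T}z_S$. Using (\ref{eq:ident}) and $n-|z|=\sum_i(1-z_i)^2$, we see that $R(|z|)$ is a sum of functions $(z_S\psi)^2$, where $|S|=T$ and $\psi$ is a polynomial of degree at most $\deg F+2$. By (\ref{eq:ident}) and (\ref{eq:notch}),
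\[\ell\cdot(z_S\psi)^2\succeq\ell_S(z_S\psi)^2\succeq(z_S\psi)^2\succeq0\,,\]
which proves (\ref{eq:far}).

Next we check that $1-\Phi$ and $1-\Phi-\Theta$ are admissible. The degree bound is immediate. At an integer $y\in[0,T-1]$, the terms with $j>y$ vanish because of the binomial coefficient, and those with $j<y$ because of $F$. Hence $\Phi(y)=1$ and $\Theta(y)=0$. For real $y\in[T,n]$ and $j<T$, Lemma~\ref{lem:poly} gives $0\leq\binom yjF(y-j)^2\leq4^{-(T-j)}$. Therefore
\[\Phi(y)\leq\frac13\,,\qquad \Theta(y)\leq\frac{Cn}{3}\,4^{-(T-\nu)}\leq\frac13\,.\]

Finally, combine (\ref{eq:near}) with (\ref{eq:far}) for these two polynomials:
\[\ell=\ell\cdot\Phi(|z|)+\ell\cdot(1-\Phi(|z|))\succeq 1-\Phi(|z|)-\Theta(|z|)\succeq0\,.\qedhere\]
\end{proof}

\begin{theorem}\label{thm:UB}
For every non-empty $A\subseteq\bits^n$ and every integer $\nu$ with $n^{1/3}\leq\nu\leq n$,
\[\rk(\mathcal L_\nu(A))\leq2^{n/4+O(\sqrt{\nu n}\,\log^2(en/\nu))}\,.\]
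If $A$ has notch at most $\nu$, the same bound holds for $\sxc(\conv(A))$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:margin} to the function $f$ equal to $1$ on $A$ and to $-1$ elsewhere. For $\tau\notin A$, the restriction of $f(\tau)f+Ch_\tau$ to $A$ is $Ch_\tau-1$. So the assumption of Proposition~\ref{prop:exact} holds with $k=2^{n/4+O(n^{2/3}\log n)}$.

Let $T:=2\nu+\lceil\log(Cn)\rceil$, so that $\nu\leq T=O(\nu)$. If $T\geq n$, then $\nu=\Omega(n)$ and the trivial bound $2^n$ suffices. Otherwise, apply Proposition~\ref{prop:exact}. The term $n^{2/3}\log n$ is $O(\sqrt{\nu n}\log^2(en/\nu))$, as is seen by considering $\nu\leq\sqrt n$ and $\nu>\sqrt n$ separately. The last statement follows from Theorem~\ref{thm:fact}.
\end{proof}

Part 2 of Theorem~\ref{thm:main} follows, since $\sqrt\delta\log^2(e/\delta)\to0$ as $\delta\to0$. For the upper bound in part 1, take $\nu=\lceil n^{1/3}\rceil$ and use the next lemma with $p=1/2$.

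\begin{lemma}\label{lem:random}
Include each point of $\bits^n$ in $A$ independently with probability $p\geq 2n/2^n$. With probability $1-o(1)$, the notch of $A$ is at most $\lceil\log(2n/p)\rceil$.
\end{lemma}

\begin{proof}
A face with at least $2n/p$ vertices misses $A$ with probability at most $e^{-2n}$. The cube has $3^n$ non-empty faces.
\end{proof}

\section{The lower bound}\label{sec:lower}

The following argument is that of \cite{Rothvoss,BDP}, with a cruder normalization that is enough for our purpose.

\begin{lemma}\label{lem:count}
For $n\leq k\leq2^n$, at most $2^{O(nk^4)}$ sets $A\subseteq\bits^n$ satisfy $\sxc(\conv(A))\leq k$.
\end{lemma}

\begin{proof}
We may assume $2\leq|A|<2^n$. By Theorem~\ref{thm:fact}, there are psd $k\times k$ matrices with $\ip{U_\sigma}{V_x}=h_\sigma(x)-1$ for $\sigma\in\bits^n\setminus A$ and $x\in A$. Let $J:=(\sum_xV_x)^{1/2}$, and let $J^+$ be its pseudoinverse. Replacing $U_\sigma$ by $JU_\sigma J$ and $V_x$ by $J^+V_xJ^+$ preserves the inner products. Afterwards, $\|V_x\|\leq1$ and $\mathrm{tr}\,U_\sigma=\sum_x\ip{U_\sigma}{V_x}\leq n2^n$.

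Regard $h_\sigma$ as an affine function on $\R^n$. The pairs $(U_\sigma,h_\sigma-1)$ then lie in a space of dimension $L:=k^2+n+1$. Among them, choose a basis of their span of maximum volume, indexed by $\sigma_1,\dots,\sigma_r$ with $r\leq L$. By Cramer's rule, every pair is a combination of the basis with coefficients in $[-1,1]$. Let $\tilde U_i$ be $U_{\sigma_i}$ with its entries rounded to multiples of $1/(4Lk^2)$. For $\|V\|\leq1$, rounding changes $\ip{U_{\sigma_i}}{V}$ by at most $1/(4L)$.

We claim that $y\in\bits^n$ belongs to $A$ iff some psd matrix $V$ with $\|V\|\leq1$ satisfies
\[|\ip{\tilde U_i}{V}-(h_{\sigma_i}(y)-1)|\leq1/(4L)\qquad\text{for all }i\,.\]
If $y\in A$, take $V=V_y$. Suppose that $y\notin A$ and such a $V$ exists. Expanding $(U_y,h_y-1)$ in the basis gives $|\ip{U_y}{V}-(h_y(y)-1)|\leq1/2$. This is impossible, as $\ip{U_y}{V}\geq0$ and $h_y(y)=0$.

Hence $A$ is determined by the $O(k^2)$ pairs $(\sigma_i,\tilde U_i)$, and each of them can be written down using $O(nk^2)$ bits.
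\end{proof}

Let $k=\lfloor\delta(2^n/n)^{1/4}\rfloor$ for a small constant $\delta>0$. For large $n$, the lemma then counts at most $2^{2^{n-1}}$ of the $2^{2^n}$ sets. This completes the proof of Theorem~\ref{thm:main}.

The same two bounds determine the exponent in other settings.

\begin{corollary}
Include each point of $\bits^n$ in $A$ independently with probability $p$, where $2^{-o(n)}\leq p\leq1/2$. With probability $1-o(1)$, $\sxc(\conv(A))=2^{\frac n4(1+o(1))}$.
\end{corollary}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:random} and Theorem~\ref{thm:UB}. Any particular set occurs with probability at most $(1-p)^{2^n}\leq e^{-p2^n}$. So the lower bound follows from Lemma~\ref{lem:count} with $k=\lfloor\delta(p2^n/n)^{1/4}\rfloor$.
\end{proof}

A matroid of rank $r$ on $n$ elements, $0<r<n$, is \emph{sparse paving} if its bases are all $r$-sets outside a family $\mathcal H$ of $r$-sets, no two of which have a symmetric difference of size two. Its \emph{base polytope} is the convex hull of the characteristic vectors of the bases.

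\begin{corollary}
The largest semidefinite extension complexity of the base polytope of a sparse paving matroid on $n$ elements is $2^{\frac n4(1+o(1))}$.
\end{corollary}

\begin{proof}
Members of $\mathcal H$ have rank $r-1$, and every other set $S$ has rank $\min(|S|,r)$. By Edmonds' theorem \cite{Edmonds}, the base polytope is therefore cut out of the hyperplane $\sum_ix_i=r$ by the inequalities $0\leq x_i\leq1$ and $\sum_{i\in S}x_i\leq r-1$, $S\in\mathcal H$. On this hyperplane, the last inequality is equivalent to $h_\sigma-2\geq0$, where $\sigma$ is the characteristic vector of $S$. If $A$ is the vertex set, the functions $x_i$, $1-x_i$ and $h_\sigma-2$ thus generate $\mathcal L(A)$, and they all lie in $\mathcal L_2(A)$. Theorems~\ref{thm:fact} and \ref{thm:UB} give the upper bound.

For the lower bound, we use the construction of \cite{GS}. Sort the $\lfloor n/2\rfloor$-subsets of $\{1,\dots,n\}$ by their sum modulo $n$. Some class has $\Omega(2^n/n^{3/2})$ members, and each of its subfamilies can serve as $\mathcal H$. This gives $2^{\Omega(2^n/n^{3/2})}$ different base polytopes, and Lemma~\ref{lem:count} applies.
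\end{proof}

\end{document}
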